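\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{defin}{Definition}
\newtheorem{lemma}{Lemma}
\newcommand{\re}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mcal}[1]{\mathcal{#1}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\fint}{-\!\!\!\!\!\!\int}
\numberwithin{equation}{section}

\title{Failure of Percival's Conjecture for Smooth Mixed Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Percival's conjecture predicts that, when phase space is divided into an integrable part and an ergodic part, almost every eigenfunction lives on just one of the two. We show that this is false for smooth Schr\"odinger operators in dimension two. We construct a $C^\infty$ metric $g$ and a $C^\infty$ potential $V$ on the sphere such that the geodesic flow has a sharply divided phase space, while no positive density subsequence of eigenfunctions of $-\Delta_g+V$ concentrates on the ergodic part. The main tool is a theorem realizing Hamiltonian perturbations of the round geodesic flow by Riemannian metrics. It also gives smooth convex surfaces whose geodesic flow has positive metric entropy.
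\end{abstract}

\maketitle

\section{Introduction}

When the classical flow is ergodic, the theorem of Shnirelman \cite{Shn}, Zelditch \cite{Zel87}, and Colin de Verdi\`ere \cite{CdV} describes almost all high energy eigenfunctions. For mixed systems, the expected description is a conjecture of Percival \cite{Perc}. Up to a set of density zero, the eigenfunctions should split into a \emph{regular} family, concentrating on the invariant tori, and an \emph{irregular} family, concentrating on the rest of phase space. The densities of the two families should be the Liouville measures of the two regions. (See \cite[Conjecture 1.1]{Gom} for a formulation for Laplacians.)

Galkowski \cite{Gal} proved one half of this picture: on an ergodic component $U$, the defect measures of a full density subsequence are multiples of the Liouville measure $\mu_L$ (see also Rivi\`ere \cite{Riv}). He left open the other half, namely that the mass on $U$ is $0$ or $1$. Gomes \cite{Gom} proved this dichotomy for almost every member of a family of mushroom billiards. Gomes \cite{GomKAM} and Gomes--Hassell \cite{GH} obtained partial results for almost every member of a family of KAM systems, and Marklof--O'Keefe \cite{MO} treated quantum maps with divided phase space. In the opposite direction, degeneracy or hidden symmetry can make eigenfunctions ignore a decomposition of phase space, as in the examples of Zelditch \cite{Zel92} and Gutkin \cite{Gut}. There, however, the pieces being mixed carry the same kind of dynamics. We know of no earlier example with smooth coefficients in which an integrable region is mixed with an ergodic one, and our purpose is to construct one.

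We work on $M=S^2$ with
$$H=-\Delta_g+V,\qquad H\varphi_j=E_j\varphi_j,\qquad E_1\le E_2\le\dots,$$
where $g$ is a smooth metric, $V\in C^\infty(M;\re)$, and $\{\varphi_j\}$ is an orthonormal basis. The classical system is the geodesic flow on $S^*M$, and $\mu_L$ is normalized to have mass one. A \emph{defect measure} of a subsequence is a weak limit point of the distributions $a\mapsto\la\Op(a)\varphi_j,\varphi_j\ra$, $a\in C^\infty(S^*M)$. A subsequence \emph{concentrates} on a closed set if all its defect measures are supported there. We write $\iota(x,\xi)=(x,-\xi)$ for time reversal.

\begin{theorem}\label{thm:main}
Let $0<\gamma<1$ and $\e>0$. There exist a $C^\infty$ metric $g$ and a $C^\infty$ potential $V$ on $S^2$, arbitrarily $C^\infty$ close to the round metric and to $0$, with the following properties.
\begin{enumerate}
\item There is an invariant decomposition $S^*M=\mcal R\sqcup U_+\sqcup U_-$. The set $\mcal R$ is open and foliated by invariant Lagrangian tori, with smooth action-angle variables. The sets $U_+$ and $U_-=\iota U_+$ are smooth closed solid tori, the flow is ergodic on each of them, and $|\mu_L(U_+\cup U_-)-\gamma|<\e$.
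\item There are disjoint open invariant sets $W_\pm\supset U_\pm$ with $\mu_L(W_+\cup W_-)>1-\e$, and integers $N_k\to\infty$, such that the following holds. For every orthonormal eigenbasis there are sets $\Lambda_k\subset\{1,\dots,N_k\}$ with $|\Lambda_k|/N_k\to1$ and $\min\Lambda_k\to\infty$ such that any defect measure $\mu$ of a sequence $\varphi_{j_k}$, $j_k\in\Lambda_k$, satisfies
$$\mu|_{W_\pm}=c_\pm\,\mu_L|_{W_\pm}\quad\text{for some }c_\pm\ge0.$$
\end{enumerate}
\end{theorem}

Thus, at the scales $N_k$, almost all eigenfunctions have the same density on the two sides of $\partial U_\pm$. Percival's conjecture predicts an irregular family of density about $\gamma$ and a regular family of density about $1-\gamma$. Instead we have the following.

\begin{cor}\label{cor:main}
For every eigenbasis of the operator in Theorem \ref{thm:main}, no subsequence of positive lower density concentrates on $U_+\cup U_-$, and any subsequence concentrating on $\overline{\mcal R}$ has lower density less than $\e$.
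\end{cor}

\noindent{\bf Remarks:}
\begin{enumerate}
\item The sets $U_\pm$ satisfy the dynamical hypotheses of \cite{Gal}. So the multiple of $\mu_L$ obtained there need not be $0$ or the one corresponding to full mass.
\item The potential does not affect the classical flow, but it is essential to our proof. We do not settle the case $V\equiv0$, and we have two ergodic components exchanged by $\iota$ rather than one. Hence the formulation in \cite[Conjecture 1.1]{Gom} is not itself disproved. Conjugating by the ground state turns $H-E_1$ into the Laplacian of $g$ with respect to a smooth density, so the theorem does apply to weighted Laplacians.
\item The tori in $W_\pm\setminus U_\pm$ all have the same rotation number, and the failure is proved along a sequence of scales. The theorem is compatible with the conjecture holding for typical systems.
\end{enumerate}

The flow is built by the conjugation method of Anosov and Katok \cite{AK}. Katok \cite{Kat} used this method to make ergodic \emph{Finsler} perturbations of the round sphere. Conjugation does not preserve the class of Riemannian metrics, and our first task is to return to that class.

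Let $L=|\xi|$ be the round norm on $T^*S^2\setminus0$, let $\phi$ be the longitude, and put $J=\xi_\phi$ and $u=J/L\in[-1,1]$. Call a function even or odd according to its parity under $\iota$. For $0<\delta<1$, let $\mcal Q_\delta$ be the affine space of smooth real even functions, homogeneous of degree $1$, that equal $L$ on $\{|u|\le\delta\}$. Let $\mcal G$ be the group of homogeneous symplectomorphisms of $T^*S^2\setminus 0$ commuting with $\iota$. In Section \ref{sec:metrics} we prove the following.

\begin{theorem}\label{thm:realize}
There is a smooth map $q\mapsto(\rho_q,\eta_q)\in C^\infty(S^2)\times\mcal G$, defined near $L$ in $\mcal Q_\delta$ and equal to $(0,\id)$ at $L$, such that
$$(e^{-\rho_q}L)\circ\eta_q=q.$$
In particular, $\eta_q$ conjugates the Hamiltonian flow of $q$ to the geodesic flow of the metric $g_q=e^{2\rho_q}g_{\rm round}$.
\end{theorem}

\noindent{\bf Remark:} Combining the Funk transform with a Nash--Moser iteration goes back to Guillemin's construction of Zoll surfaces \cite{Gui}; see also Ambrozio--Marques--Neves \cite{AMN}. In those works the geodesics to be produced are all closed. Here the flow on $\{|u|>\delta\}$ is an arbitrary small perturbation.

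\medskip
In Section \ref{sec:normal} we lift Theorem \ref{thm:realize} to operators, and in Section \ref{sec:ergodic} we produce the ergodic components. The mixing of eigenfunctions is proved in Section \ref{sec:QE} by the following mechanism. At each stage of the construction the flow on $W_\pm$ is periodic. Defect measures are then invariant under a second flow, generated by an average of the lower order terms, as in the work of Weinstein \cite{Wein} and Maci\`a--Rivi\`ere \cite{MR} on Zoll manifolds. We choose $V$ so that this second flow crosses $\partial U_\pm$. A much smaller change of rotation number then turns its generator into a coboundary. This lets the construction continue without disturbing the eigenfunctions already controlled.

Finally, in Section \ref{sec:example} we give a purely classical application.

\begin{theorem}\label{thm:entropy}
There are $C^\infty$ metrics on $S^2$, arbitrarily $C^\infty$ close to the round one and hence positively curved, whose geodesic flow has positive entropy with respect to the Liouville measure.
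\end{theorem}

\noindent{\bf Remark:} Donnay's spheres with positive metric entropy \cite{Don} contain regions of negative curvature. Finsler examples near the round metric are due to Burago--Ivanov \cite{BI} in dimension four, and to Burago--Chen--Ivanov \cite{BCI} in general. As in \cite{BCI}, the entropy here comes from the theorem of Berger and Turaev \cite{BT}.

\section{From Hamiltonians to Metrics}\label{sec:metrics}

Let $Z$ be the space of rays in $T^*S^2\setminus0$, so that functions of degree $0$ are functions on $Z$. Let $\pi$ be the projection to $S^2\subset\re^3$. A positive function $q$ of degree $1$ identifies $Z$ with $\{q=1\}$. It therefore defines a flow on $Z$, with generator $H_q=\{q,\cdot\}$, and an invariant Liouville probability measure $\mu_q$.

The word \emph{tame} means smooth tame in the sense of Hamilton \cite{Ham}. We use freely that products, compositions, inverses of diffeomorphisms, solutions of ordinary differential equations, and nondegenerate implicit functions are tame \cite[Part II]{Ham}. The form of the Nash--Moser theorem that we need is \cite[Theorem III.3.3.1]{Ham}:

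\medskip
{\it Let $\mcal A(f,y)$ be a tame map between tame spaces, defined near a point $(f_0,y_0)$ where it vanishes. Suppose there are tame maps $R(f,y)h$, linear in $h$, and $\mcal E(f,y)\{h,h'\}$, bilinear in $h,h'$, with
$$D_y\mcal A(f,y)\,R(f,y)h=h+\mcal E(f,y)\{\mcal A(f,y),h\}.$$
Then there is a tame map $f\mapsto y(f)$ near $f_0$ with $y(f_0)=y_0$ and $\mcal A(f,y(f))=0$.}

\medskip
We begin with a family of integral operators on the sphere. Let $k(m,e,s)$ be a smooth function of orthogonal unit vectors $m,e\in\re^3$ and of $s\in[0,\pi]$. Assume that $k=0$ for $s\ge2\pi/3$ and that $k(-m,-e,s)=k(m,e,s)$. Define
$$T_k\nu(m)=\int_0^\pi\!\!\int_{e\perp m}k(m,e,s)\,\nu(m\cos s+e\sin s)\,de\,ds.$$
We let $T_k$ act on functions on $S^2$ satisfying $\nu(-m)=\nu(m)$.

\begin{lemma}\label{lem:tame}
Suppose that $T_{k_0}:L^2\to H^1$ is an isomorphism. Then, for $k$ near $k_0$ in $C^6$, the operator $T_k$ is invertible on $C^\infty$, and $(k,f)\mapsto T_k^{-1}f$ is tame.
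\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eqn:L2H1}
\|T_k\|_{L^2\to H^1}\le C\|k\|_{C^6}.
\end{equation}
Away from $s=0$ the kernel is bounded in $C^6$. The remaining part is, in local coordinates, a finite sum of operators
$$\nu\mapsto\iint\tilde k(z,r,\theta)\,\nu(z-re^{i\theta})\,dr\,d\theta,$$
with $\tilde k$ compactly supported and $\|\tilde k\|_{C^6}\le C\|k\|_{C^6}$. If $\tilde k$ does not depend on $z$, this is a Fourier multiplier. The dyadic piece $r\sim2^{-i}$ contributes at most $C\|\tilde k\|_{C^2}2^{-i}(1+2^{-i}|\xi|)^{-2}$ to the multiplier, and the sum over $i$ is at most $C\|\tilde k\|_{C^2}(1+|\xi|)^{-1}$. Expanding $\tilde k$ in a Fourier series in $z$ costs four more derivatives and gives \eqref{eqn:L2H1}.

Hence $T_k:L^2\to H^1$ is uniformly invertible near $k_0$. The conjugates of $T_k$ by rotations form a smooth family of such isomorphisms, so $T_k^{-1}$ preserves $C^\infty$. If $\Omega$ is an infinitesimal rotation, acting also on $(m,e)$, then $[\Omega,T_k]=T_{\Omega k}$. Applying $l$ such fields to $T_k\nu=f$ and using \eqref{eqn:L2H1} gives
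$$\|\nu\|_{H^l}\le C_l\Big(\|f\|_{H^{l+1}}+\sum_{i=1}^l\|k\|_{C^{6+i}}\|\nu\|_{H^{l-i}}\Big).$$
Since $\|k\|_{C^6}$ is bounded, induction on $l$ and interpolation yield
$$\|\nu\|_{H^l}\le C_l\big(\|f\|_{H^{l+1}}+\|k\|_{C^{6+l}}\|f\|_{H^1}\big).$$
The inverse is continuous, because $T_k^{-1}-T_{k'}^{-1}=T_k^{-1}T_{k'-k}T_{k'}^{-1}$. A continuous family of inverses satisfying tame estimates is smooth tame \cite[Theorem II.3.1.1]{Ham}.
\end{proof}

Next, we describe a chart on $\mcal G$. For a quaternion $z\neq0$, put $x=z\mathbf j\bar z/|z|^2$ and $\xi=z\mathbf k\bar z$. This identifies $(\re^4\setminus0)/\pm1$ with $T^*S^2\setminus0$. The form $\xi\cdot dx$ becomes $2\la z\mathbf i,dz\ra$, so the symplectic form has constant coefficients, and $\iota$ becomes the linear map $z\mapsto z\mathbf j$. Elements of $\mcal G$ near the identity are therefore exactly the maps
$$z-\tfrac12H_S(z)\ \longmapsto\ z+\tfrac12H_S(z),$$
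with $S$ small, odd, and homogeneous of degree $2$ in $z$. This is the midpoint generating function, and we use $S$ as a chart. A variation $\dot S$ changes $\eta$ by composition on the right with the Hamiltonian flow of $\dot S\circ\frac12(\id+\eta)$. Thus variations of $\eta$ correspond, tamely, to arbitrary odd Hamiltonians of degree $1$ in $\xi$.

The following lemma solves a cohomological equation with no small divisors, by using the freedom to add a function on the base. It will be applied both to the metric and to the potential.

\begin{lemma}\label{lem:linear}
For $(q,\eta)\in\mcal Q_\delta\times\mcal G$ near $(L,\id)$ and even $f\in C^\infty(Z)$, there are $h\in C^\infty(S^2)$ and odd $\chi\in C^\infty(Z)$ with
\begin{equation}\label{eqn:cohom}
h\circ\pi\circ\eta+H_q\chi=f.
\end{equation}
They can be chosen real for real $f$, linear in $f$, and tame in $(q,\eta,f)$.
\end{lemma}

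\begin{proof}
\emph{Step 1: orbit segments.} Oriented great circles are labelled by $m=x\times\xi/|\xi|\in S^2$, and $m_3=u$. We attach to each $m$ a segment $\Gamma_m$ of an orbit of $H_q$.
\begin{itemize}
\item If $|m_3|\le\delta$, then $\Gamma_m$ is the closed orbit over the great circle $m$. It is an orbit because $q=L$ there.
\item If $m_3>0$, start from the point where the great circle $m$ crosses the half meridian $\{\phi=0\}$, and follow $H_q$ until the first return to $\{\phi=0\}$. The set $\{u\ge\delta\}$ is invariant and $H_q\phi>0$ on it, so this is well defined.
\item If $m_3<0$, put $\Gamma_m=\iota\Gamma_{-m}$.
\end{itemize}
The definitions agree where they overlap. So, for even $f$, the function $If(m)=\int_{\Gamma_m}f\,dt$ is smooth and satisfies $If(-m)=If(m)$.

Suppose that $If=0$. On $\{u>0\}$, define $\chi_+$ by integrating $f$ along the flow from the last crossing of $\{\phi=0\}$. Because $If=0$, this is continuous across the section. It solves $H_q\chi_+=f$ on both sides and vanishes on the section, so it is smooth. On $\{u<0\}$ use $-\chi_+\circ\iota$. On $\{|u|<\delta\}$, where the flow is $2\pi$-periodic, use $\frac1{2\pi}\int_0^{2\pi}t\,f\circ\exp(tH_q)\,dt$. We glue these three solutions with a partition of unity depending only on $u$ and varying only in $\{\delta/2<|u|<\delta\}$, where $H_qu=0$. Taking the odd part gives an odd solution of $H_q\chi=f$, and all these operations are tame.

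It therefore suffices to find a tame right inverse of $h\mapsto I(h\circ\pi\circ\eta)$.

\emph{Step 2: the incidence relation.} The curves $c_m=\pi\eta(\Gamma_m)$ are close to the great circles $m^\perp$, and $c_{-m}=c_m$. Those which are not closed have their endpoints close to the arc
$$\Sigma=\{\phi=0\}\cap\{x_1\ge\delta/2\}.$$
This arc contains no antipodal pair. Hence there is $\beta\in C^\infty(S^2)$, vanishing near $\Sigma$, with $\beta(x)+\beta(-x)=1$.

Near $\supp\beta$, each $c_m$ is a graph over $m^\perp$, depending smoothly on $m$. Subtract the height of this graph, cut off to a fixed small neighborhood of $m^\perp$, from $x\cdot m$. This gives a function $\Phi(x,m)$, defined for $x$ near $\supp\beta$ and all $m$, such that $\Phi(x,-m)=-\Phi(x,m)$ and $c_m=\{\Phi(\cdot,m)=0\}$ there. Writing $\delta_0$ for the Dirac mass, we have
$$I(h\circ\pi\circ\eta)(m)=\int_{S^2}h(x)\,w(x,m)\,\delta_0(\Phi(x,m))\,dx\qquad\text{if }\supp h\subset\supp\beta,$$
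with a smooth weight $w(x,m)=w(x,-m)$. Both $\Phi$ and $w$ are tame in $(q,\eta)$. At $(L,\id)$ they are $x\cdot m$ and $1$.

\emph{Step 3: backprojection.} For $\nu$ with $\nu(-m)=\nu(m)$, put
$$h_\nu(x)=\beta(x)\int_{S^2}\delta_0(\Phi(x,m'))\,\nu(m')\,dm'.$$
Since $d_{m'}\Phi\ne0$ on $\{\Phi=0\}$, this is smooth and tame in $(q,\eta,\nu)$. Choose a smooth $\zeta$, vanishing for $s\ge2\pi/3$, with $\zeta(s)+\zeta(\pi-s)=1$. Write $m'=m\cos s+e\sin s$, so that $dm'=\sin s\,de\,ds$. By symmetry under $m'\mapsto-m'$, we may insert the factor $2\zeta(s)$ in the integral. For $0\le s\le2\pi/3$,
$$\Phi(x,m')=\Phi(x,m)\cos s+\Phi_1(x,m,e,s)\sin s,$$
where $\Phi_1$ is smooth and equals $x\cdot e$ at $(L,\id)$. It follows that $I(h_\nu\circ\pi\circ\eta)=T_k\nu$, with
$$k(m,e,s)=2\zeta(s)\int_{S^2}\beta(x)\,w(x,m)\,\delta_0(\Phi(x,m))\,\delta_0(\Phi_1(x,m,e,s))\,dx.$$
The common zeros of $\Phi$ and $\Phi_1$ are nondegenerate and close to $x=\pm m\times e$. So $k$ is smooth, and tame in $(q,\eta)$.

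At $(L,\id)$, the identity $\beta(x)+\beta(-x)=1$ shows that $T_k$ is half the square of the Funk transform. On spherical harmonics of even degree $l$ it is multiplication by $2\pi^2P_l(0)^2\asymp(1+l)^{-1}$, where $P_l$ is the Legendre polynomial. Thus Lemma \ref{lem:tame} applies, and we take $h=h_\nu$ with $\nu=T_k^{-1}If$.
\end{proof}

Now, we prove Theorem \ref{thm:realize}.

\begin{proof}
Define the even function of degree $0$
$$\mcal A(q;\rho,\eta)=\log\big((e^{-\rho}L)\circ\eta\big)-\log q.$$
It vanishes at $(L;0,\id)$. Vary $\rho$ by $h$, and vary $\eta$ by composing on the right with the Hamiltonian flow of $q\chi$, where $\chi\in C^\infty(Z)$ is odd. The variation of $\mcal A$ is
$$-h\circ\pi\circ\eta+\{q\chi,\log q+\mcal A\}=-h\circ\pi\circ\eta-H_q\chi+\{q\chi,\mcal A\}.$$
Given an even $f$, let $(h,\chi)$ be the solution of \eqref{eqn:cohom} with right hand side $-f$. The variation is then $f+\{q\chi,\mcal A\}$, and the error is tame and bilinear in $(\mcal A,f)$. The Nash--Moser theorem stated above completes the proof.
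\end{proof}

\section{From Classical to Quantum Normal Forms}\label{sec:normal}

Fix $0<2\delta<u_0<u_1<1$ and define
$$\mcal C=\{u\ge u_0\},\qquad\mcal S=\{u\ge u_1\}.$$
The set $\mcal S$ will become $U_+$, and the interior of $\mcal C$ will become $W_+$. Choose a smooth even function $\theta$ with $\theta(u)=0$ for $|u|\le\delta$ and $\theta(u)=|u|$ for $|u|\ge2\delta$. For small $\alpha$, our model Hamiltonian is
$$b_\alpha=L\,(1+\alpha\theta(u))\in\mcal Q_\delta.$$
It is completely integrable, and it equals $L+\alpha J$ near $\mcal C$.

The flows of $L$ and $J$ generate a free torus action on $\{|u|<1\}$. Let $\psi_1,\psi_2$ be the angles conjugate to $L,J$. On $\mcal C$ put $v=J/b_\alpha$, an increasing function of $u$, and let $v_0<v_1<v_2$ be its values at $u=u_0,u_1,1$. The measure $\mu_{b_\alpha}$ is a constant multiple of $dv\,d\psi_1\,d\psi_2$ there.

If $\alpha=r/n$ in lowest terms, then the flow of $b_\alpha$ on $\mcal C$ is periodic. Its orbits in $\{u<1\}$ are labelled by $v$ and $\vartheta=n\psi_2-r\psi_1\in\re/2\pi\mathbb Z$. For functions $f,f'$ of $(v,\vartheta)$ we have
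\begin{equation}\label{eqn:bracket}
\{b_\alpha^if,\,b_\alpha^jf'\}=n\,b_\alpha^{i+j-1}\big(\partial_vf\,\partial_\vartheta f'-\partial_\vartheta f\,\partial_vf'\big),\qquad\{b_{\alpha+t},\vartheta\}=nt.
\end{equation}

All operators act on half densities, and $\Psi^i$ denotes the classical pseudodifferential operators of order $i$. For $|V|<1/4$ put
$$A_{q,V}=\big(-\Delta_{g_q}+V+\tfrac14\big)^{1/2},\qquad B_\alpha=A_{L,0}+\alpha D_\phi,\qquad D_\phi=-i\partial_\phi.$$
We recall the following standard facts (see \cite{DG} and \cite[Chapters 18, 25, 29]{Hor}).
\begin{itemize}
\item The operator $A_{q,V}\in\Psi^1$ depends smoothly on $(q,V)$. Its principal symbol is $p=e^{-\rho_q}L$ and its subprincipal symbol is $0$. Adding $V'$ to $V$ changes it by an element of $\Psi^{-1}$ with symbol $V'/2p$.
\item Let $\mcal F$ be the group generated by the propagators of smooth families of self-adjoint operators in $\Psi^1$ with vanishing subprincipal symbol. Each $F\in\mcal F$ has a canonical transformation $\kappa_F$, and $P\mapsto F^*PF$ pulls back both the principal and the subprincipal symbol by $\kappa_F$. A smooth path of homogeneous symplectomorphisms starting at the identity lifts to such a propagator, and the conjugated operators then depend smoothly on the parameter.
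\item If $Y\in\Psi^{-1}$ is self-adjoint and $P\in\Psi^1$, then $e^{iY}\in\mcal F$. Moreover, $e^{-iY}Pe^{iY}-P\in\Psi^{-1}$ has symbol $\{\sigma(P),\sigma(Y)\}$.
\end{itemize}

The eigenvalues of $A_{L,0}$ are $l+\frac12$ and those of $D_\phi$ are integers. So, if $\alpha=r/n$, then $e^{2\pi inB_\alpha}=\pm1$. Averaging over this periodic group gives the following.
\begin{equation}\label{eqn:average}
\begin{minipage}{0.85\textwidth}
If $\alpha$ is rational, then any real homogeneous symbol supported in the interior of $\mcal C$ and commuting with $b_\alpha$ is the principal symbol of a self-adjoint operator which commutes exactly with $B_\alpha$, has vanishing subprincipal symbol, and is microsupported in the interior of $\mcal C$.
\end{minipage}
\end{equation}

Let $\mcal N$ be an open neighborhood of $(L,0,0)$ in $\mcal Q_\delta\times C^\infty(S^2;\re)\times\re$. We take it small enough that the above definitions make sense and Lemma \ref{lem:linear} applies to $(q,\eta_q)$. We write $P\equiv P'$ if $P-P'$ has order $-2$ in some conic neighborhood of $\mcal C$.

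\begin{defin}\label{def:type}
Let $B\in B_\alpha+\Psi^{-1}$ be self-adjoint. A point $(q,V,\alpha)\in\mcal N$ has \emph{type $B$}, with conjugacy $\omega\in\mcal G$, if $\omega=\id$ on $\{|u|\le u_1\}$, $q\circ\omega=b_\alpha$, and there is $F\in\mcal F$ with
$$\kappa_F=\eta_q\circ\omega,\qquad F^*A_{q,V}F\equiv B.$$
A point of type $B_\alpha$ is called \emph{normal}. We let $\mcal X$ be the closure in $\mcal N$ of the set of normal points.
\end{defin}

The point $(L,0,0)$ is normal. The space $\mcal X$ is a closed subset of an open subset of a Fr\'echet space, so it is a Baire space. At each of its points,
\begin{equation}\label{eqn:island}
q=b_\alpha\quad\text{on }\{|u|\le u_1\}.
\end{equation}
In particular, $\mcal S$ and $\mcal C$ are invariant under the flow of $q$. Note also that every conjugacy $\omega$ preserves $\mcal S$ and $\mcal C$.

The next lemma says that the normal form can be deformed at will.

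\begin{lemma}\label{lem:deform}
Let $(q,V,\alpha)$ have type $B$ with conjugacy $\omega$.
\begin{enumerate}
\item For small $t$ there are $V_t$, tending to $V$ as $t\to0$, such that $(b_{\alpha+t}\circ\omega^{-1},V_t,\alpha+t)$ has type $B+tD_\phi$ with conjugacy $\omega$.
\item If $Q\in\Psi^{-1}$ is self-adjoint, then there is $V'$ such that, for small $t$, the point $(q,V+tV',\alpha)$ has type $B+tQ$ with conjugacy $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $q_t=b_{\alpha+t}\circ\omega^{-1}\in\mcal Q_\delta$. Lift the path $\eta_{q_t}\circ\eta_q^{-1}$ to a propagator $G_t\in\mcal F$ with $G_0=1$. Then $G_tF$ has canonical transformation $\eta_{q_t}\circ\omega$. Consider
$$(G_tF)^*A_{q_t,V}\,G_tF-B-tD_\phi.$$
Its principal and subprincipal symbols vanish near $\mcal C$, so it has order $-1$ there. Its symbol $e_t$ of order $-1$ is real and smooth in $t$, and $e_0=0$ on a fixed neighborhood of $\mcal C$.

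Multiply $-(b_{\alpha+t}e_t)\circ\omega^{-1}$ by a cutoff supported in that neighborhood and equal to $1$ near $\mcal C$, and extend the result to an even function $f_t$ on $Z$. Apply Lemma \ref{lem:linear} to $(q_t,\eta_{q_t},f_t)$. This gives $h_t$ and $\chi_t$, smooth in $t$ and zero at $t=0$. With $y_t=(\chi_t\circ\omega)/b_{\alpha+t}$, equation \eqref{eqn:cohom} becomes
$$e_t+\frac{h_t\circ\pi\circ\eta_{q_t}\circ\omega}{b_{\alpha+t}}+\{b_{\alpha+t},y_t\}=0\quad\text{near }\mcal C.$$
Put $V_t=V+2h_t$ and $F_t=G_tFe^{iY_t}$, where $Y_t\in\Psi^{-1}$ is self-adjoint with symbol $y_t$. The left hand side above is the symbol of order $-1$ of $F_t^*A_{q_t,V_t}F_t-B-tD_\phi$, which proves the claim.

(2) The same argument applies with $q_t=q$, $G_t=1$, and $e_t=-t\sigma(Q)$. In this case $h_t$ is linear in $t$.
\end{proof}

\section{Ergodicity for Subsets}\label{sec:ergodic}

We show that the flow on $\mcal S$ is ergodic at a generic point of $\mcal X$. This is the argument of Anosov--Katok \cite{AK}, in the Baire category form of Fathi--Herman \cite{FH}. The only addition is that the conjugacies must be quantized.

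For $a\in C(Z)$, let $\la a\ra_T$ be the average of $a$ along the flow of $q$ over $[0,T]$, and define
$$\mcal D(a)=\inf_{T>0}\int_{\mcal S}\Big|\la a\ra_T-\fint_{\mcal S}a\,d\mu_q\Big|^2d\mu_q.$$
By von Neumann's theorem, the infimum equals the limit as $T\to\infty$. The flow on $\mcal S$ is ergodic if $\mcal D(a)=0$ for a dense set of $a$.

\begin{lemma}\label{lem:ergodic}
For every $a\in C(Z)$ and $\e>0$, the set $\{\mcal D(a)<\e\}$ is open and dense in $\mcal X$.
\end{lemma}

\begin{proof}
For fixed $T$ the integral is continuous in $q$, so the set is open. To prove density, start from a normal point with conjugacy $\omega$. By Lemma \ref{lem:deform}(1) we may assume that $\alpha=r/n$. Let $\bar a(v,\vartheta)$ be the average of $a\circ\omega$ over the closed orbits of $b_\alpha$ in $\mcal S$. It is continuous on the annulus $[v_1,v_2]\times\re/2\pi\mathbb Z$.

We claim that there is a smooth Hamiltonian $K_0$, compactly supported in the open annulus, whose time one map $\tau_0$ makes
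\begin{equation}\label{eqn:AK}
\int_{v_1}^{v_2}\Big|\,\fint\bar a\circ\tau_0(v,\vartheta)\,d\vartheta-\fint\bar a\,dv\,d\vartheta\,\Big|^2dv
\end{equation}
as small as we like. Cut the annulus into $l$ congruent rectangles $[v_1,v_2]\times[2\pi i/l,2\pi(i+1)/l]$. Identify each affinely with the unit square, and rotate each square by a quarter turn. A circle $\{v=\text{const}\}$ is sent to $l$ equally spaced segments crossing the annulus. So \eqref{eqn:AK} is small for this discontinuous map when $l$ is large.

It remains to smooth the quarter turn. The function $f=\sin\pi x\,\sin\pi y$ on the square is invariant under it. Hence, on the curve $\{f=c\}$, the Hamiltonian flow of $f$ performs a quarter turn in a quarter of its period $T(c)$. Take $\beta\in C_c^\infty((0,1))$ with $\beta'=T/4$ on $[\e',1-\e']$. The time one map of $\beta(f)$ is a quarter turn outside a set whose area tends to $0$ with $\e'$. Since $\bar a$ is bounded, the claim follows.

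Put $K=b_\alpha K_0(v,\vartheta)/n$ on $\mcal S$, and extend $K$ to an odd function vanishing on $\{|u|\le u_1\}$. By \eqref{eqn:bracket}, its time one map $\tau\in\mcal G$ preserves $b_\alpha$ and induces $\tau_0$ on the orbits in $\mcal S$. Quantize $K|_{\mcal S}$ as in \eqref{eqn:average}. Quantize $K|_{\iota\mcal S}$ by any self-adjoint operator microsupported in $\{u<0\}$ with vanishing subprincipal symbol. The sum generates $G\in\mcal F$ with $\kappa_G=\tau$ and $G^*B_\alpha G\equiv B_\alpha$. Since $\tau$ preserves $\mcal C$, replacing $F$ by $FG$ shows that our point is also normal with conjugacy $\omega\circ\tau$.

Now apply Lemma \ref{lem:deform}(1) with this new conjugacy and with $\alpha+t$ irrational. The new flow is conjugated by $\omega\circ\tau$ to that of $b_{\alpha+t}$, which is uniquely ergodic on each torus in $\mcal S$. So the limit of $\la a\ra_T\circ\omega\circ\tau$ is the average of $a\circ\omega\circ\tau$ over these tori, namely $\fint\bar a\circ\tau_0\,d\vartheta$. As $t\to0$, the density of $\mu_{b_{\alpha+t}}$ converges uniformly to that of $\mu_{b_\alpha}$. Hence $\mcal D(a)$ converges to a bounded multiple of \eqref{eqn:AK}, and it is less than $\e$ for small $t$.
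\end{proof}

\section{Quantum Ergodicity Beyond the Ergodic Component}\label{sec:QE}

Fix a linear quantization $\Op:C^\infty(Z)\to\Psi^0$ on half densities. At a point of $\mcal X$, let $\Pi_E$ be the spectral projections of $H=-\Delta_{g_q}+V$, and let $\mu_L$ be the Liouville measure of $g_q$ on $Z$. For $N$ with $E_N<E_{N+1}$, define
$$\mcal V_N(a)=\Big(\frac1N\sum_{E\le E_N}\|\Pi_E\Op(a)\Pi_E\|_{HS}^2\Big)^{1/2}.$$
This is a seminorm in $a$. For every eigenbasis,
\begin{equation}\label{eqn:anybasis}
\frac1N\sum_{j\le N}|\la\Op(a)\varphi_j,\varphi_j\ra|^2\le\mcal V_N(a)^2.
\end{equation}
The local Weyl law states that $N^{-1}\sum_{j\le N}\|P\varphi_j\|^2\to\|\sigma(P)\|^2_{L^2(\mu_L)}$ for $P\in\Psi^0$. It follows that
\begin{equation}\label{eqn:weyl}
\limsup_{N\to\infty}\mcal V_N(a)\le\|a-\sigma(P)\|_{L^2(\mu_L)}\qquad\text{whenever }\Pi_EP\Pi_E=0\text{ for all }E.
\end{equation}
Finally, let $W_+=\eta_q(\{u>u_0\})$. Let $d(a)$ be the distance in $L^2(\mu_L)$ from $a$ to the functions which vanish outside $W_+$ and have mean zero. For fixed $a$, it is continuous on $\mcal X$.

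\begin{lemma}\label{lem:quantum}
Let $a_1,\dots,a_k\in C^\infty(Z)$. The set of points of $\mcal X$ for which there is $N>k$ with $E_N<E_{N+1}$ and
$$\mcal V_N(a_i)<d(a_i)+1/k,\qquad i=1,\dots,k,$$
is open and dense.
\end{lemma}

\begin{proof}
The eigenvalues, and the spectral projections of separated groups of eigenvalues, are continuous on $\mcal X$. Splitting an eigenvalue only discards off-diagonal blocks in the definition of $\mcal V_N$. Hence $\mcal V_N(a_i)$ is upper semicontinuous and the set is open. We prove density in three steps.

\emph{Step 1: a long period.} Start from a normal point and put $\kappa=\eta_q\circ\omega$, so that $\kappa^*\mu_L=\mu_{b_\alpha}$. Choose functions
$$f_i=\sum_{|l_1|,|l_2|\le D}f_{i,l}(u)\,e^{i(l_1\psi_1+l_2\psi_2)},\qquad f_{i,l}\in C_c^\infty((u_0,1)),$$
such that
\begin{equation}\label{eqn:approx}
\int f_i\,d\mu_{b_\alpha}=0,\qquad\|a_i\circ\kappa-f_i\|_{L^2(\mu_{b_\alpha})}<d(a_i)+1/k.
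\end{equation}
By Lemma \ref{lem:deform}(1), move to an arbitrarily close normal point with $\alpha=r/n$ in lowest terms and $n>D$. This changes $\kappa$, $\mu_{b_\alpha}$, and $d(a_i)$ arbitrarily little. After correcting $f_{i,0}$ by a small multiple of a fixed bump function, \eqref{eqn:approx} still holds at the new point.

Regard $f_{i,0}$ as a function of $v$. It has integral zero, so $f_{i,0}=\partial_vx_i$ with $x_i\in C_c^\infty((v_0,v_2))$. Choose a real $c\in C_c^\infty((v_0,v_2))$ equal to $1$ near the supports of all the $x_i$.

\emph{Step 2: a second flow.} Let $Q\in\Psi^{-1}$ be self-adjoint with symbol
$$\sigma(Q)=b_\alpha^{-1}c(v)\sin\vartheta.$$
By Lemma \ref{lem:deform}(2), for small $s\ne0$ we can change $V$ by $O(s)$ to obtain a point of type $B_\alpha+sQ$, with the same $q$, $\alpha$, and $\omega$.

We claim that this point lies in $\mcal X$. By Lemma \ref{lem:deform}(1), it is a limit as $t\to0$ of points of type $B_{\alpha+t}+sQ$. For $t\neq0$ let $Y\in\Psi^{-1}$ be self-adjoint with symbol
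$$\sigma(Y)=\frac{s}{nt}\,b_\alpha^{-1}c(v)\cos\vartheta.$$
By \eqref{eqn:bracket}, $\{b_{\alpha+t},\sigma(Y)\}=-s\,\sigma(Q)$, and therefore
$$e^{-iY}(B_{\alpha+t}+sQ)e^{iY}\equiv B_{\alpha+t}.$$
So the approximating points are normal, which proves the claim.

\emph{Step 3: the variance.} We work at the point of type $B_\alpha+sQ$. Write $A=A_{q,V}$, and let $F$ be as in Definition \ref{def:type}. Let $\mcal K$ be the closure in $L^2(\mu_{b_\alpha})$ of the linear space
$$\{\sigma(P)\circ\kappa:\ P\in\Psi^0,\ \Pi_EP\Pi_E=0\text{ for all }E\}.$$
By \eqref{eqn:weyl} and \eqref{eqn:approx}, it suffices to show that $f_i\in\mcal K$. We may then take any sufficiently large $N$ with $E_N<E_{N+1}$.

Taking $P=i[A,FXF^*]$ with $X\in\Psi^0$ shows that $\{b_\alpha,x\}\in\mcal K$ for all $x\in C^\infty(Z)$. Since $n>D$, we have $l_1+\alpha l_2\ne0$ for each $l\neq0$ occurring in $f_i$. Hence all those terms of $f_i$ belong to $\mcal K$.

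For the remaining term $f_{i,0}$, let $y\in C^\infty(\re/2\pi\mathbb Z)$. Apply \eqref{eqn:average} to the real and imaginary parts of $x_i(v)y(\vartheta)$. This gives $X\in\Psi^0$ with that symbol, commuting with $B_\alpha$ and microsupported in the interior of $\mcal C$. Then
$$F^*[A,FXF^*]F=[F^*AF,X]=s[Q,X]\mod\Psi^{-3}.$$
Thus $P=iA^2[A,FXF^*]$ belongs to $\Psi^0$, and $\Pi_EP\Pi_E=0$ for all $E$. By \eqref{eqn:bracket}, and because $c=1$ near $\supp x_i$,
$$\sigma(P)\circ\kappa=s\,b_\alpha^2\,\{\sigma(Q),x_iy\}=-sn\,f_{i,0}(v)\,y(\vartheta)\cos\vartheta.$$
We can choose $y$ so that $y\cos\vartheta$ is arbitrarily close to $1$ in $L^2$. Hence $f_{i,0}\in\mcal K$.
\end{proof}

\noindent{\bf Remark:} Step 3 is where the eigenfunctions cross $\partial U_+$. The function $x_i$ need not vanish at $v=v_1$, although $\{v=v_1\}$ is an invariant torus at every point of $\mcal X$.

\medskip
We now prove Theorem \ref{thm:main}.

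\begin{proof}
Take $u_1=1-\gamma$ and $u_0<\min(u_1,\e/2)$. Let $a_1,a_2,\dots\in C^\infty(Z)$ be dense in $C(Z)$. By Baire's theorem, the points of $\mcal X$ lying in all the sets of Lemma \ref{lem:ergodic} (for $a=a_i$ and $\e=1/k$) and of Lemma \ref{lem:quantum} (for $a_1,\dots,a_k$) are dense. Choose such a point $(q,V,\alpha)$ as close as desired to $(L,0,0)$. Put $g=g_q$ and
$$\mcal R=\eta_q(\{|u|<u_1\}),\qquad U_\pm=\eta_q(\{\pm u\ge u_1\}),\qquad W_\pm=\eta_q(\{\pm u>u_0\}).$$

The map $\eta_q$ conjugates the flow of $q$ to the geodesic flow and commutes with $\iota$. By \eqref{eqn:island}, all these sets are invariant, and $L\circ\eta_q^{-1}$, $J\circ\eta_q^{-1}$ are action variables on the cone over $\mcal R$. Since $\mcal D(a_i)=0$ for all $i$, the flow is ergodic on $U_+$, and by time reversal on $U_-$. On the round sphere $u$ is uniformly distributed on $[-1,1]$. So the stated bounds on the measures of $U_\pm$ and $W_\pm$ hold when $q$ is close enough to $L$. This proves (1).

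Lemma \ref{lem:quantum} gives $N_k>k$ with $\mcal V_{N_k}(a_i)<d(a_i)+1/k$ for $i\le k$. For any $a\in C^\infty(Z)$, applying \eqref{eqn:weyl} with $P=0$ to $a-a_i$ gives
$$\limsup_{k\to\infty}\mcal V_{N_k}(a)\le d(a_i)+\|a-a_i\|_{L^2(\mu_L)}\le d(a)+2\|a-a_i\|_{L^2(\mu_L)}.$$
Hence $\mcal V_{N_k}(a)\to0$ for every $a\in C_c^\infty(W_+)$ of mean zero. Complex conjugation commutes with $H$ and replaces the symbol $a$ by $\bar a\circ\iota$. So the same holds for $W_-$.

Take a countable family of such functions which is uniformly dense among them. By \eqref{eqn:anybasis}, Chebyshev's inequality, and a diagonal argument, there are sets $\Lambda_k\subset[\sqrt{N_k},N_k]$ with $|\Lambda_k|/N_k\to1$ and
$$\max_{j\in\Lambda_k}|\la\Op(a)\varphi_j,\varphi_j\ra|\to0$$
for each $a$ in the family. A defect measure $\mu$ as in (2) therefore annihilates every $a\in C_c^\infty(W_\pm)$ with $\int a\,d\mu_L=0$. Thus $\mu|_{W_\pm}$ is a multiple of $\mu_L|_{W_\pm}$.
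\end{proof}

We next deduce Corollary \ref{cor:main}.

\begin{proof}
A set of indices of positive lower density meets $\Lambda_k$ for all large $k$. If the corresponding eigenfunctions concentrated on $U_+\cup U_-$, we would get a defect measure supported there with $\mu|_{W_\pm}=c_\pm\mu_L|_{W_\pm}$. Since $\mu_L(W_\pm\setminus U_\pm)>0$, this forces $c_\pm=0$ and then $\mu=0$. But $\mu$ is a probability measure.

Now let $S$ index a subsequence concentrating on $\overline{\mcal R}$. Defect measures along $S\cap\Lambda_k$ vanish on the interior of $U_\pm$, so again $c_\pm=0$. Choose a smooth real $a$ equal to $1$ outside $W_+\cup W_-$ with $\int a^2\,d\mu_L<\e$. Then $\|\Op(a)\varphi_j\|\to1$ uniformly for $j\in S\cap\Lambda_k$. The local Weyl law gives $\limsup|S\cap\Lambda_k|/N_k<\e$, and the claim follows because $|\Lambda_k|/N_k\to1$.
\end{proof}

\section{An application}\label{sec:example}

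We conclude with the proof of Theorem \ref{thm:entropy}. Berger and Turaev \cite{BT} proved Herman's conjecture: every $C^\infty$ neighborhood of the identity among area preserving diffeomorphisms of the closed disk contains a map with positive metric entropy.

Let $y$ be the latitude. In $\{u>0\}$, the level set $\{L=1\}$ is a graph $\xi_\phi=h_0(y,\xi_y)$. Its trajectories, parametrized by $\phi$, are those of the Hamiltonian $-h_0$ in the $(y,\xi_y)$ plane. This planar flow is $2\pi$-periodic and preserves the open disk $O=\{h_0>\delta\}$.

Let $f$ be a Berger--Turaev map of a closed disk in $O$. Extend its generating function and cut it off. This extends $f$ to the end point of a $C^\infty$ small Hamiltonian isotopy compactly supported in $O$. Composing the isotopy with the flow of $-h_0$ shows that the extension is the time $2\pi$ map of $-h_0+h_1(\phi,y,\xi_y)$, where $h_1$ is small and compactly supported in $(0,2\pi)\times O$.

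Let $q\in\mcal Q_\delta$ be the function whose unit level set in $\{u>0\}$ is $\xi_\phi=h_0-h_1$. Its return map to $\{\phi=0\}$ extends $f$. By Abramov's formula, its flow has positive entropy with respect to $\mu_q$. As $f$ tends to the identity, $q$ tends to $L$. By Theorem \ref{thm:realize}, the metric $g_q$ then tends to the round metric, and its geodesic flow is conjugate to the flow of $q$ by a map preserving the Liouville measures. \qed

\begin{thebibliography}{99}

\bibitem{AMN} L. Ambrozio, F. C. Marques, and A. Neves. Riemannian metrics on the sphere with Zoll families of minimal hypersurfaces. arXiv:2112.01448.

\bibitem{AK} D. V. Anosov and A. B. Katok. New examples in smooth ergodic theory. Ergodic diffeomorphisms. Trans. Moscow Math. Soc. 23 (1970), 1--35.

\bibitem{BT} P. Berger and D. Turaev. On Herman's positive entropy conjecture. Adv. Math. 349 (2019), 1234--1288.

\bibitem{BCI} D. Burago, D. Chen, and S. Ivanov. Flexibility of sections of nearly integrable Hamiltonian systems. Commun. Contemp. Math. 25 (2023).

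\bibitem{BI} D. Burago and S. Ivanov. Boundary distance, lens maps and entropy of geodesic flows of Finsler metrics. Geom. Topol. 20 (2016), 469--490.

\bibitem{CdV} Y. Colin de Verdi\`ere. Ergodicit\'e et fonctions propres du laplacien. Comm. Math. Phys. 102 (1985), 497--502.

\bibitem{Don} V. J. Donnay. Geodesic flow on the two-sphere, I: Positive measure entropy. Ergodic Theory Dynam. Systems 8 (1988), 531--553.

\bibitem{DG} J. J. Duistermaat and V. Guillemin. The spectrum of positive elliptic operators and periodic bicharacteristics. Invent. Math. 29 (1975), 39--79.

\bibitem{FH} A. Fathi and M. Herman. Existence de diff\'eomorphismes minimaux. Ast\'erisque 49 (1977), 37--59.

\bibitem{Gal} J. Galkowski. Quantum ergodicity for a class of mixed systems. J. Spectr. Theory 4 (2014), 65--85.

\bibitem{Gom} S. Gomes. Percival's conjecture for the Bunimovich mushroom billiard. Nonlinearity 31 (2018); arXiv:1504.07332.

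\bibitem{GomKAM} S. Gomes. KAM Hamiltonians are not quantum ergodic. arXiv:1811.07718.

\bibitem{GH} S. Gomes and A. Hassell. Semiclassical scarring on tori in KAM Hamiltonian systems. arXiv:1811.11346.

\bibitem{Gui} V. Guillemin. The Radon transform on Zoll surfaces. Adv. Math. 22 (1976), 85--119.

\bibitem{Gut} B. Gutkin. Note on converse quantum ergodicity. Proc. Amer. Math. Soc. 137 (2009), 2795--2800.

\bibitem{Ham} R. S. Hamilton. The inverse function theorem of Nash and Moser. Bull. Amer. Math. Soc. 7 (1982), 65--222.

\bibitem{Hor} L. H\"ormander. \emph{The Analysis of Linear Partial Differential Operators III, IV.} Springer, 1985.

\bibitem{Kat} A. B. Katok. Ergodic perturbations of degenerate integrable Hamiltonian systems. Math. USSR Izv. 7 (1973), 535--571.

\bibitem{MR} F. Maci\`a and G. Rivi\`ere. Concentration and non-concentration for the Schr\"odinger evolution on Zoll manifolds. Comm. Math. Phys. 345 (2016), 1019--1054.

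\bibitem{MO} J. Marklof and S. O'Keefe. Weyl's law and quantum ergodicity for maps with divided phase space. Nonlinearity 18 (2005), 277--304.

\bibitem{Perc} I. C. Percival. Regular and irregular spectra. J. Phys. B 6 (1973), L229--L232.

\bibitem{Riv} G. Rivi\`ere. Remarks on quantum ergodicity. J. Mod. Dyn. 7 (2013), 119--133.

\bibitem{Shn} A. Shnirelman. Ergodic properties of eigenfunctions. Uspekhi Mat. Nauk 29 (1974), 181--182.

\bibitem{Wein} A. Weinstein. Asymptotics of eigenvalue clusters for the Laplacian plus a potential. Duke Math. J. 44 (1977), 883--892.

\bibitem{Zel87} S. Zelditch. Uniform distribution of eigenfunctions on compact hyperbolic surfaces. Duke Math. J. 55 (1987), 919--941.

\bibitem{Zel92} S. Zelditch. Quantum ergodicity on the sphere. Comm. Math. Phys. 146 (1992), 61--71.

\end{thebibliography}
\end{document}
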